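# Type D webs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give planar generators and relations for the category of fundamental representations of the quantum group of $\mathfrak{so}_{2n}$, including both half-spin representations. This solves Kuperberg's spider problem for the last classical family. The same relations present the category of tilting modules at roots of unity of quantum characteristic greater than $2n$, and for $\mathrm{Spin}_{2n}$ in characteristic $p>2n$. The proof uses $q$-deformed Howe duality with the $\imath$quantum group of $\mathfrak{so}_m$.

## 1. Introduction

### 1.1. Earlier work

Kuperberg [Ku] asked for a presentation, by planar generators and relations ("webs"), of the monoidal category generated by the fundamental representations of a quantum group. He solved the problem in rank at most two. Type $A$ was solved by Cautis, Kamnitzer and Morrison [CKM], type $C$ by Bodish, Elias, Rose and Tatham [BERT], and type $B$ in July 2026 by Bodish, Elias and Rose [BER]. Versions for tilting modules are known in types $A$ [El] and $C_2$ [Bo].

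Type $D$ has remained open. As noted in [BER, §1.1], no web category had appeared even for $\mathfrak{so}_8$. The closest results are the following.

- Bodish–Wu [BW] and Bodish–Tubbenhauer [BT] give webs for orthogonal groups. These exclude the spin representations.
- McNamara–Savage [MS] construct a full functor from a diagram category with crossings and a spin strand. They do not give generators for its kernel.
- Wenzl [We] proves first and second fundamental theorems for the centralizer algebras of tensor powers of the spin representation, in the semisimple setting.

### 1.2. The presentation

Let $\Bbbk$ be a field and $q\in\Bbbk^\times$. Let $[j]$ be the value at $q$ of the Laurent polynomial $(q^j-q^{-j})/(q-q^{-1})$, and put
$$\{j\}=q^j+q^{-j},\qquad \beta_k=\{1\}\{2\}\cdots\{n-k-1\}.$$
Throughout we assume
$$2\,[1][2]\cdots[2n]\neq0 .\tag{1}$$

Let $U$ be Lusztig's divided-power quantum group of $\mathfrak{so}_{2n}$ over $\Bbbk$ with parameter $t=-q^{-1}$. Modules are finite-dimensional integrable weight modules. The fundamental Weyl modules are $V_1,\dots,V_{n-2},S_+,S_-$. Let $\mathbf{Fund}_n$ be the full subcategory on their tensor products.

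Let $n\ge3$. The objects of $\mathbf{Web}_n$ are words in the letters $\mathbf 1,\dots,\mathbf{n-2},+,-$, and $\mathbf 0$ denotes the empty word. Duals are $\mathbf k^*=\mathbf k$ and $\sigma^*=(-1)^n\sigma$ for $\sigma=\pm$. Morphisms are linear combinations of planar diagrams up to isotopy, with self-dual strands unoriented. The generating vertices are
$$Y_k^\sigma:\mathbf k\to\sigma\otimes(-1)^{n-k}\sigma\qquad(1\le k\le n-2),$$
$$M_k:\mathbf k\otimes\mathbf 1\to\mathbf{k-1},\qquad M_k':\mathbf 1\otimes\mathbf k\to\mathbf{k-1}\qquad(2\le k\le n-2),$$
where $M_2'$ is the rotation of $M_2$. Thus a vertex is determined by its cyclically ordered labels. We let $Y_0^\sigma$ be the cup and $M_1=M_1'$ the cap. Let $\bar Y_k^\sigma:\sigma\otimes(-1)^{n-k}\sigma\to\mathbf k$ be the rotated vertex (or cap) with this boundary.

We allow formal direct sums, and write
$$S=(+)\oplus(-),\quad Y_k=Y_k^++Y_k^-,\quad \bar Y_k=\bar Y_k^++\bar Y_k^-,\quad \cup=Y_0,\quad\cap=\bar Y_0 .$$
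So $\bar Y_k$ is the half-turn of $Y_k$. Define
$$B=(\cap\otimes1\otimes1)(1\otimes Y_1\bar Y_1\otimes1)(1\otimes1\otimes\cup),$$
$$H_k=(1\otimes\cap\otimes1)(Y_k\otimes Y_1),\qquad H_k'=(1\otimes\cap\otimes1)(Y_1\otimes Y_k).$$
The web $B$ consists of two vertical spin strands joined by a rung labelled $\mathbf 1$. It reverses both signs. The web $H_k$ is a U-shaped spin strand with legs $\mathbf k$ and $\mathbf 1$ hanging from it.

The relations are as follows, with $0\le k,l\le n-2$.

**(W1)** $\ \bar Y_l^\sigma Y_k^\sigma=\delta_{kl}\,\beta_k\,1_{\mathbf k}$ for $k\equiv l \pmod 2$.

**(W2)** $\ BY_k=[n-k]\,Y_k$.

**(W3)** $\ BH_k=[n-k-1]H_k+Y_{k-1}M_k$ and $BH_k'=[n-k-1]H_k'+Y_{k-1}M_k'$, for $k\ge1$.

**(W4)** $\ \displaystyle B|_{\sigma\otimes\sigma}=\sum_{n-k\text{ even}}\frac{[n-k]}{\beta_k}\,Y_k^{-\sigma}\bar Y_k^{\sigma}$.

**(W5)** $\ \displaystyle B^2|_{\sigma\otimes-\sigma}=1+\sum_{n-k\text{ odd}}\frac{[n-k-1][n-k+1]}{\beta_k}\,Y_k^{\sigma}\bar Y_k^{\sigma}$.

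Every diagram here has at most four boundary points and at most four vertices.

### 1.3. Results

**Theorem A.** *Let $n\ge3$ and assume (1). There is a $\Bbbk$-linear pivotal equivalence $\Phi:\mathbf{Web}_n\to\mathbf{Fund}_n$ with $\mathbf k\mapsto V_k$ and $\pm\mapsto S_\pm$. It identifies the additive Karoubi envelope of $\mathbf{Web}_n$ with the category of tilting $U$-modules.*

The case $\Bbbk=\mathbb C(q)$ is Kuperberg's problem in type $D$. The theorem also applies when $q^2$ is a complex root of unity of order greater than $2n$. For $q=-1$ it applies to $\mathrm{Spin}_{2n}$ in characteristic $p>2n$. We make no claim when (1) fails.

The main step concerns the following algebra. For $m,n\ge0$, let $\mathcal A_{m,n}$ have generators $B_1,\dots,B_{m-1},P_1,\dots,P_m$ and these relations.

**(A1)** $B_iB_j=B_jB_i$ if $|i-j|>1$, and $B_i^2B_j-[2]B_iB_jB_i+B_jB_i^2=B_j$ if $|i-j|=1$.

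**(A2)** The $P_j$ are commuting involutions. The element $P_j$ anticommutes with $B_i$ if $j\in\{i,i+1\}$, and commutes with it otherwise.

**(A3)** $(1+\sigma P_iP_{i+1})\prod_{|j|\le n,\ (-1)^j=\sigma}(B_i-[j])=0$ for $\sigma=\pm1$.

Relations (A1) define the $\imath$quantum group $\mathbf U^\imath(\mathfrak{so}_m)$.

**Theorem B.** *Let $n\ge1$, $m\ge0$, and assume (1). The action constructed in §3 is an isomorphism $\phi:\mathcal A_{m,n}\to\operatorname{End}_U\big((S_+\oplus S_-)^{\otimes m}\big)$.*

For generic $q$, Theorem B is a form of Wenzl's theorem. To my knowledge it is new in the non-semisimple case, and Theorem A is new for every $n\geq4$.

### 1.4. Method

We use the construction of Howe duality by Bae and Kwon [BK]; earlier forms of this duality are in [ST, We]. Basis vectors of the $m$-th tensor power of the spin module are read as $m\times n$ matrices. The algebra $U$, with parameter $-q^{-1}$, acts on the rows, and $U_q(\mathfrak{gl}_m)$ acts on the columns. The subalgebra $\mathbf U^\imath(\mathfrak{so}_m)$ then commutes with $U$.

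We show that the rung $B$ is the generator of $\mathbf U^\imath(\mathfrak{so}_2)$. This lets us compute the web coefficients one column at a time. Since $\mathbf U^\imath(\mathfrak{so}_m)$ does not depend on $n$, we can also prove completeness of the relations by induction on the number of columns.

The reduction of webs to a Howe-dual algebra comes from [CKM], and [BER] use an $\imath$quantum group for this purpose in type $B$. Our induction adapts Wenzl's splitting of tensor powers into "old" and "new" parts, which rests on Jones's basic construction.

## 2. Preliminaries

From (1) and the identities $[j]\{j\}=[2j]$ and $[a]^2-[b]^2=[a-b][a+b]$, we get
$$\{j\}\ne0\ \text{ for }|j|\le n,\qquad [a]\ne[b]\ \text{ for }a\ne b,\ |a|+|b|\le2n.\tag{2}$$
Given (A2), relation (A3) therefore says that
$$B_i=\sum_{|j|\le n}[j]\,e_{i,j},\qquad P_iP_{i+1}=\sum_{|j|\le n}(-1)^je_{i,j},$$
where the $e_{i,j}$ are orthogonal idempotents with sum $1$. They are polynomials in $B_i$.

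**Lemma 1.** *Let $e_{-n},\dots,e_n$ be orthogonal idempotents with sum $1$ in a $\Bbbk$-algebra, and let $b=\sum[j]e_j$. Suppose $x$ anticommutes with $\sum(-1)^je_j$. Then $b^2x-[2]bxb+xb^2=x$ if and only if $e_ixe_j=0$ whenever $|i-j|\ne1$.*

*Proof.* We have
$$e_i(b^2x-[2]bxb+xb^2-x)e_j=([i]-[j-1])([i]-[j+1])\,e_ixe_j .$$
If $i\equiv j\pmod 2$, then $e_ixe_j=0$ by anticommutation. Otherwise $|i|+|j\pm1|$ is even, hence at most $2n$, and (2) applies. ∎

Let $\Delta(\lambda)$ and $\nabla(\lambda)$ be the Weyl and dual Weyl modules. Both have the classical Weyl character. A module is *tilting* if it has both a $\Delta$-filtration and a $\nabla$-filtration. We use the following standard facts. See [Ja, II.E and II.H], and [RH, Ka] for arbitrary fields and parameters.

- **(T1)** If $M$ has a $\Delta$-filtration and $N$ has a $\nabla$-filtration, then $\operatorname{Ext}^1(M,N)=0$ and $\dim\operatorname{Hom}(M,N)=\sum_\lambda(M:\Delta(\lambda))(N:\nabla(\lambda))$.
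- **(T2)** Tilting modules are closed under tensor products and summands. The indecomposable ones, $T(\lambda)$, are classified by their highest weights. There is a surjection $T(\lambda)\to\nabla(\lambda)$ whose kernel is filtered by $\nabla(\mu)$ with $\mu<\lambda$.
- **(T3)** Let $\pi$ be a set of dominant weights that is closed downwards in the dominance order. A $\nabla$-filtered module $W$ has a submodule $W_\pi$ filtered by $\nabla(\lambda)$ with $\lambda\in\pi$, such that $W/W_\pi$ is filtered by $\nabla(\lambda)$ with $\lambda\notin\pi$.

**Lemma 2.** *Let $\pi$ be as in (T3). Let $T$ be a tilting module whose indecomposable summands are, up to multiplicity, exactly the $T(\lambda)$ with $\lambda\in\pi$. For every tilting module $W$, composition*
$$\operatorname{Hom}(T,W)\otimes_{\operatorname{End}T}\operatorname{Hom}(W,T)\to\operatorname{End}(W)$$
*is injective, and its image has dimension $\sum_{\lambda\in\pi}(W:\Delta(\lambda))^2$.*

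*Proof.* Call a module $N$ *$\pi$-good* if it is filtered by $\nabla(\lambda)$ with $\lambda\in\pi$. Such an $N$ is a quotient of a direct sum of summands of $T$, with $\pi$-good kernel. For $N=\nabla(\lambda)$ this is (T2). It passes to extensions by the horseshoe argument, using (T1).

Splicing two such sequences gives a presentation $T_1\to T_0\to N\to0$. By (T1), it stays exact under $\operatorname{Hom}(T,-)$ and $\operatorname{Hom}(W,-)$. The natural map
$$\operatorname{Hom}(T,N)\otimes_{\operatorname{End}T}\operatorname{Hom}(W,T)\to\operatorname{Hom}(W,N)$$
is bijective with $T_0$ or $T_1$ in place of $N$, and hence is bijective for $N$.

Take $N=W_\pi$. By (T1), $\operatorname{Hom}(T,W_\pi)=\operatorname{Hom}(T,W)$, and $\operatorname{Hom}(W,W_\pi)\subseteq\operatorname{End}(W)$ has the stated dimension. ∎

## 3. The commuting actions

In §§3–4 we allow any $n\ge1$, and $S,B,\cup,\cap$ denote the module and maps defined below. We match them with the webs of the same names in §5.

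The simple roots are $\epsilon_i-\epsilon_{i+1}$ and $\epsilon_{n-1}+\epsilon_n$, and $\rho=(n-1,\dots,1,0)$. For $n=1$ there are no roots, and modules are $\frac12\mathbb Z$-graded vector spaces. The coproduct is
$$E\mapsto E\otimes1+K\otimes E,\qquad F\mapsto F\otimes K^{-1}+1\otimes F,\qquad K\mapsto K\otimes K.$$

The spin module $S$ has a basis $v_x$ indexed by $x\in\{\pm\frac12\}^n$, with
$$E_\alpha v_x=v_{x+\alpha},\qquad F_\alpha v_x=v_{x-\alpha},\qquad K_\alpha v_x=t^{(\alpha,x)}v_x .$$
A vector whose index is out of range is zero. Put $Pv_x=\prod_i(2x_i)\,v_x$. The $\pm1$-eigenspaces of $P$ are $S_\pm$. They are minuscule, hence simple and tilting.

Let $s_i$ change the sign of the $i$-th coordinate, and let $\nu=n(n-1)/4$. Define
$$B(v_x\otimes v_y)=\sum_{i:\,x_i\ne y_i}q^{\sum_{r<i}(x_r-y_r)}\,v_{s_ix}\otimes v_{s_iy},\tag{3}$$
$$\cup=\sum_xq^{(\rho,x)+\nu}\,v_x\otimes v_{-x},\qquad\cap(v_x\otimes v_y)=\delta_{x,-y}\,q^{(\rho,x)-\nu}.$$
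All exponents are integers, and the two zigzag identities are immediate. We write $\langle u,v\rangle=\cap(u\otimes v)$ and extend this pairing to tensor products by nested caps. On $S^{\otimes m}$, let $B_i$ be $B$ in positions $i,i+1$, and let $P_i$ be $P$ in position $i$.

**Proposition 3.**

(a) *The maps $B,\cup,\cap$ are $U$-linear.*

(b) *We have $B=\sum_{|j|\le n}[j]e_j$ and $P_1P_2=\sum(-1)^je_j$, for orthogonal idempotents $e_j$ with sum $1$. The image of $e_j$ has the character of $\bigwedge^{n-j}\mathbb C^{2n}$. In particular, $\operatorname{im}e_{n-k}\cong V_k$ for $1\le k\le n-2$.*

(c) *The operators $B_i,P_i$ satisfy (A1)–(A3).*

(d) *The operator $B$ is self-adjoint, $\cap\cup=2\beta_0$, and $\cup\cap=2\beta_0e_n$.*

(e) *For $n\ge2$, we have $(1\otimes1\otimes\cap)(1\otimes B\otimes1)(\cup\otimes1\otimes1)=2\beta_1e_{n-1}$.*

*Proof.* Part (a) and relations (A1) are identities between matrices over $\mathbb Z[q^{\pm1}]$. It suffices to check them over $\mathbb Q(q)$, which also takes care of the divided powers.

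(a) Let $\alpha=\epsilon_i-\epsilon_{i+1}$. The operators $E_\alpha,F_\alpha$ involve only coordinates $i,i+1$, and they preserve $x_i+x_{i+1}$ and $y_i+y_{i+1}$. So they commute with the terms of (3) of index other than $i,i+1$. The remaining two terms reduce us to $n=2$.

Put $a=v_{+-}$, $b=v_{-+}$, $c=v_{++}$, $d=v_{--}$. For the $\mathfrak{sl}_2$ of $\alpha$, the vectors $a,b$ span a doublet, while $c,d$ are invariant. On a tensor of one of $a,b$ with one of $c,d$, in either order, $B$ is the flip. It kills $a\otimes a$, $b\otimes b$, $c\otimes c$ and $d\otimes d$. Finally,
$$B(a\otimes b)=qB(b\otimes a)=q\,c\otimes d+d\otimes c,$$
$$B(c\otimes d)=qB(d\otimes c)=q\,a\otimes b+b\otimes a .$$
Since $qt=-1$, the vector $q\,a\otimes b+b\otimes a$ is invariant. So is the functional sending $a\otimes b\mapsto q$ and $b\otimes a\mapsto1$. Hence $B$ commutes with $E_\alpha$ and $F_\alpha$. The last simple root follows by conjugating with $s_n\otimes s_n$, which commutes with $B$.

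The same invariant vector and functional show that $\cup$ and $\cap$ are invariant, because $(\rho,\alpha)=1$ for every simple root $\alpha$.

(b) We induct on $n$, starting from $B=0$ on a line when $n=0$. Let $w$ be a weight vector in rank $n-1$ with eigenvalue $[j]$. Write $(\sigma,\tau)w$ for the result of prepending the coordinates $\sigma/2,\tau/2$ to the two tensor factors.

By (3), the vectors $(+,+)w$ and $(-,-)w$ have eigenvalue $[j]$, while
$$(+,-)w+q^{-j}(-,+)w\qquad\text{and}\qquad(+,-)w-q^{j}(-,+)w\tag{4}$$
have eigenvalues $[j+1]$ and $[j-1]$. These four vectors are independent because $\{j\}\ne0$. This gives both decompositions, and
$$\sum_jz^j\operatorname{ch}(\operatorname{im}e_j)=\prod_i(z+z^{-1}+\mathrm e^{\epsilon_i}+\mathrm e^{-\epsilon_i})=z^n\prod_i(1+z^{-1}\mathrm e^{\epsilon_i})(1+z^{-1}\mathrm e^{-\epsilon_i}).$$
For $1\le k\le n-2$, the module $\operatorname{im}e_{n-k}$ is tilting and has the Weyl character of $V_k$. So it is isomorphic to $V_k$.

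(c) Relation (A2) is clear, and (A3) follows from (b). For (A1) we follow [BK]. Identify $S^{\otimes m}$ with $\Lambda^{\otimes n}$ by reading columns in place of rows. Here $\Lambda$ is the quantum exterior algebra for $U_q(\mathfrak{gl}_m)$, with basis $\{\pm\frac12\}^m$.

The element $\mathsf b_i=\mathsf E_i+q^{-1}\mathsf F_i\mathsf K_i$ acts on $\Lambda$ by exchanging entries $i,i+1$ if they differ, and by zero otherwise. Its coproduct is $\mathsf b_i\otimes1+\mathsf K_i\otimes\mathsf b_i$. So it acts on $\Lambda^{\otimes n}$ as $B_i$. Up to the Chevalley involution, the $\mathsf b_i$ are the standard generators of $\mathbf U^\imath(\mathfrak{so}_m)$, which satisfy (A1) [No].

(d) The operator $B$ preserves $x+y$, and
$$\langle v_x\otimes v_y,\,v_{-y}\otimes v_{-x}\rangle=q^{(\rho,x+y)-2\nu}.$$
The coefficient of the $i$-th term of (3) is the same for $(x,y)$ as for $(-s_iy,-s_ix)$. Hence $B$ is self-adjoint.

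Iterating the first formula in (4) shows that $\cup$ spans $\operatorname{im}e_n$. Its adjoint $\cap$ therefore kills the other eigenspaces. Finally,
$$\cap\cup=\sum_xq^{(2\rho,x)}=\{0\}\{1\}\cdots\{n-1\}=2\beta_0 .$$

(e) Call the left side $B'$. By (3), $B'(v_y\otimes v_z)=0$ unless $z=-s_iy$ for some $i$. In that case
$$B'(v_y\otimes v_{-s_iy})=\sum_{x:\,x_i=y_i}q^{(\rho,\,x+s_iy)-\sum_{r<i}(x_r+y_r)}\;v_x\otimes v_{-s_ix}.$$
The exponent equals $(\rho',x'+y')$, where $x',y'$ omit the $i$-th coordinate and $\rho'$ is the vector $\rho$ for rank $n-1$.

Deleting coordinate $i$ identifies the weight space of weight $\pm\epsilon_i$ with the zero weight space in rank $n-1$. Under this identification, $B$ becomes $B$ and $B'$ becomes $\cup\cap$. By (d) in rank $n-1$, we get $B'=2\beta_1e_{n-1}$ on these weight spaces. On all other weight spaces both sides vanish, by (b). ∎

## 4. Proof of Theorem B

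Let $m\ge2$. Write $\mathcal A=\mathcal A_{m,n}$, $e=e_{1,n}$ and $J=\mathcal Ae\mathcal A$.

Let $b,x$ be two generators $B_i$ with adjacent indices, and let $e_j$ be the spectral idempotents of $b$. Put $e_j=0$ for $|j|>n$. Grade $\mathcal A$ by giving $e_{j+d}\mathcal Ae_j$ degree $d$. By Lemma 1, $x=X_++X_-$ with $X_\pm$ of degree $\pm1$. The degree zero part of the relation $x^2b-[2]xbx+bx^2=b$ reads
$$\big(\{j-1\}X_+X_--\{j+1\}X_-X_+\big)e_j=[j]\,e_j .\tag{5}$$

**Lemma 4.** *We have $\mathcal A/J\cong\mathcal A_{m,n-1}$, with generators corresponding to generators.*

*Proof.* The algebra $\mathcal A_{m,n-1}$ is the quotient of $\mathcal A$ by all the $e_{i,\pm n}$. Also $e_{i,-n}=P_ie_{i,n}P_i$. So it suffices to show that $e_{i+1,n}=0$ in any quotient where $e_{i,\pm n}=0$.

Take $b=B_{i+1}$ and $x=B_i$. By (5) and induction on $r$,
$$X_+X_-^{r+1}e_n=\frac{[2n-r][r+1]}{\{n-r\}\{n-r-1\}}\,X_-^re_n\qquad(0\le r<2n).$$
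The inductive step is the identity $[2n-r][r+1]-[2n-r+1][r]=[2n-2r]$. All these coefficients are nonzero.

In the quotient, $x$ is killed by a monic polynomial $p$ of degree $2n-1$. The component of $p(x)e_n$ of degree $1-2n$ is $X_-^{2n-1}e_n$, so this element is zero. Applying $X_+^{2n-1}$ gives $e_n=0$. ∎

Write $a\mapsto a^\uparrow$ for the homomorphism $\mathcal A_{r-1,n}\to\mathcal A_{r,n}$ that raises all indices by one.

**Lemma 5.** *We have $\mathcal Ae=\mathcal A_{m-1,n}^\uparrow\,e$ and $e\mathcal A=e\,\mathcal A_{m-1,n}^\uparrow$.*

*Proof.* The defining relations are preserved by the anti-automorphism fixing the generators, so it suffices to prove the first equality.

Let $\mathcal U_r$ be the subalgebra generated by the $B_i$ with $i\ge r$. We will show that $\mathcal U_1e=\mathcal U_2e$. This is enough: all the $P_i$ can be moved to the left of a word, $P_1$ commutes with $\mathcal U_2$, and $P_1e=(-1)^nP_2e$. The case $m=2$ is clear, so let $m\ge3$.

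*Step 1.* Put $w_i=B_2B_3\cdots B_i$ and $L=\sum_{i=2}^{m-1}\mathcal U_3w_i$. We claim that $B_2\mathcal U_3\subseteq L$. It suffices to show $w_iB_j\in L$ for $j\ge3$.

This is clear if $j>i$. If $j=i$, then (A1) gives
$$w_jB_j=[2]B_jw_j+(1-B_j^2)w_{j-1}.\tag{6}$$
If $j<i$, put $u=B_{j+2}\cdots B_i$. Then (A1) gives
$$[2]\,w_iB_j=(w_jB_j)B_{j+1}u+B_{j+1}(w_jB_j)u-B_{j+1}u\,w_{j-1}.$$
Substitute (6). Every term lies in $L$, because $w_jB_{j+1}u=w_i$, the element $u$ commutes with $w_j$ and $w_{j-1}$, and $B_{j+1}$ commutes with $w_{j-1}$.

*Step 2.* Take $b=B_1$ and $x=B_2=X_++X_-$. Let $\mathcal K=\Bbbk[B_1]\,\mathcal U_3$, a subalgebra in degree zero. We claim that
$$X_+\mathcal KX_-\subseteq\mathcal R:=\mathcal KX_-\mathcal KX_+\mathcal K+\mathcal K .\tag{7}$$

Taking degree one parts in Step 1 gives $X_+\mathcal K\subseteq\sum_i\mathcal KX_+B_3\cdots B_i$. The generators $B_4,B_5,\dots$ commute with $X_-$. So it suffices to treat $X_+X_-$ and, when $m\ge4$, the element $X_+B_3X_-$.

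The first lies in $\mathcal R$ by (5), (2) and $X_-e_{-n}=0$. For the second, put $Z=X_+X_-+X_-X_+\in\mathcal R$. The degree zero part of the relation $B_2^2B_3-[2]B_2B_3B_2+B_3B_2^2=B_3$ is
$$[2](X_+B_3X_-+X_-B_3X_+)=ZB_3+B_3Z-B_3 .$$
This proves (7).

*Step 3.* Let $F_s=\sum_{r\le s}\mathcal K(B_2\mathcal K)^re$, with $F_s=0$ for $s<0$. It is spanned by the words
$$\kappa_0X_\pm\kappa_1\cdots X_\pm\kappa_re\qquad(r\le s,\ \kappa_i\in\mathcal K).$$
A word with $r=s$ that contains an $X_+$ lies in $F_{s-1}$. Indeed, by (7) we can move its rightmost $X_+$ past every $X_-$ to its right, modulo shorter words. We then use $X_+\mathcal Ke=0$.

So $F_s/F_{s-1}$ is spanned by words involving only $X_-$. In such a word $B_1$ acts by a scalar at each position, so we may take $\kappa_i\in\mathcal U_3$. Replacing each $X_-$ by $B_2$ adds only words containing an $X_+$. Hence $F_s\subseteq\mathcal U_2e+F_{s-1}$, and the lemma follows by induction on $s$. ∎

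*Proof of Theorem B.* Proposition 3 defines $\phi$.

Let $\pi_r$ be the set of dominant weights in $(\frac r2+\mathbb Z)^n$ with $|\lambda_1|\le r/2$. It is closed downwards. We claim that the indecomposable summands of $S^{\otimes r}$ are exactly the $T(\lambda)$ with $\lambda\in\pi_r$. All dominant weights of $S^{\otimes r}$ lie in $\pi_r$, and the claim is clear for $n=1$.

For $n\ge2$, write $\lambda\in\pi_r$ as $\sum a_k\omega_k+a_+\omega_++a_-\omega_-$. Then $T(\lambda)$ is a summand of the corresponding tensor product of fundamental modules, and $2\sum a_k+a_++a_-=2\lambda_1$. Each $V_k$ and the trivial module are summands of $S\otimes S$. Since $r-2\lambda_1$ is even and nonnegative, the claim follows.

We now induct on $n$, and for fixed $n$ on $m$. The cases $m\le1$ are clear. For $m\ge2$, put
$$W=S^{\otimes m},\qquad T=S^{\otimes(m-2)},\qquad d(\lambda)=(W:\Delta(\lambda)).$$

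*The ideal $J$.* The idempotent $e$ commutes with $\mathcal A_{m-2,n}^{\uparrow\uparrow}$. By Lemma 5, there is a surjection
$$\theta:\mathcal A_{m-1,n}\otimes_{\mathcal A_{m-2,n}}\mathcal A_{m-1,n}\to J,\qquad a\otimes a'\mapsto a^\uparrow e\,a'^\uparrow .$$
By induction on $m$, we have $\mathcal A_{m-2,n}\cong\operatorname{End}T$. By induction and the zigzag identities, the maps
$$a\mapsto(1\otimes\phi(a))(\cup\otimes1_T),\qquad a'\mapsto(\cap\otimes1_T)(1\otimes\phi(a'))$$
identify the two tensor factors with the $\operatorname{End}T$-modules $\operatorname{Hom}(T,W)$ and $\operatorname{Hom}(W,T)$.

By Proposition 3(d), $2\beta_0\,\phi\theta$ becomes the composition map of Lemma 2. Hence $\phi$ is injective on $J$, and
$$\dim J=\sum_{\lambda\in\pi_{m-2}}d(\lambda)^2 .\tag{8}$$

*The quotient $\mathcal A/J$.* Suppose $n\ge2$. Let $W'\subseteq W$ be spanned by the basis tensors in which every factor has first coordinate $+\frac12$. By (3), $W'$ is stable under $\mathcal A$, and it is the rank $n-1$ tensor representation of $\mathcal A/J=\mathcal A_{m,n-1}$. By induction on $n$, this representation is faithful, and
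$$\dim\mathcal A/J=\sum_{|\lambda_1|=m/2}d(\lambda)^2 .\tag{9}$$
To justify (9), note that the multiplicities in (T1) depend only on characters, so they can be computed for the complex Lie algebra. There, the $\mathfrak{so}_{2n}$-highest weight vectors with $\lambda_1=m/2$ are exactly the $\mathfrak{so}_{2n-2}$-highest weight vectors of $W'$.

Suppose $n=1$. In $\mathcal A_{m,0}$ we have $B_i=0$ and $P_1=\dots=P_m$. This algebra is two-dimensional and acts faithfully on the span of $v_{1/2}^{\otimes m}$ and $v_{-1/2}^{\otimes m}$. So (9) holds again.

In both cases $\ker\phi\subseteq J$, so $\phi$ is injective. By (8), (9) and (T1),
$$\dim\mathcal A=\sum_\lambda d(\lambda)^2=\dim\operatorname{End}_U(W).$$
Hence $\phi$ is an isomorphism. ∎

## 5. The functor

### 5.1. The relations in spectral form

On webs, let $P$ act by $\pm1$ on the summand $\pm$ of $S$. Then (A2) holds, since the rung reverses both signs.

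The web $Y_1\bar Y_1$ is invariant under the half-turn. Hence so is $B$, and $B$ is obtained from $Y_1\bar Y_1$ by a quarter-turn in either direction. Put $R=(\bar Y_1\otimes1)(1\otimes\cup)$ and $R'=(1\otimes\bar Y_1)(\cup\otimes1)$. Isotopy gives
$$B_2(Y_k\otimes1)=(H_k\otimes1)(1_{\mathbf k}\otimes R),\qquad B_1(1\otimes Y_k)=(1\otimes H_k')(R'\otimes1_{\mathbf k}).\tag{10}$$

Now suppose that (W1) and (W2) hold. For $j=n-k\ge2$, put
$$e_j=\frac{Y_k\bar Y_k}{2\beta_k},\qquad e_{-j}=P_1e_jP_1 .$$
Relation (W1) says that $\bar Y_lY_k=2\beta_k\delta_{kl}$ and $\bar Y_lP_1Y_k=0$. So the $e_j$ with $|j|\ge2$ are orthogonal idempotents. By (W2) and its half-turn, $Be_j=e_jB=[j]e_j$. Also $P_1P_2e_j=e_jP_1P_2=(-1)^je_j$. For $j=n-k\geq2$ we have
$$e_j\pm e_{-j}=\beta_k^{-1}\sum_\sigma Y_k^{\pm\sigma}\bar Y_k^\sigma .$$

Put $f_\pm=\frac12(1\pm P_1P_2)\big(1-\sum_{|j|\ge2}e_j\big)$. Since $[j]^2-1=[j-1][j+1]$, we obtain
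$$\text{(W4)}\iff Bf_+=0,\qquad\qquad\text{(W5)}\iff(B^2-1)f_-=0 .\tag{11}$$

### 5.2. Construction of $\Phi$

Realize $V_k$ as the $[n-k]$-eigenspace of the operator (3). Give it the pairing $(2\beta_k)^{-1}\langle\ ,\ \rangle$. This is nondegenerate because $B$ is self-adjoint. The pairing on $S$ pairs $S_\sigma$ with $S_{(-1)^n\sigma}$.

Let $g$ act on weight $\mu$ by $q^{(2\rho,\mu)}$. All these pairings, and their nested products, satisfy $\langle u,v\rangle=\langle v,gu\rangle$. Module maps commute with $g$, so their left and right transposes agree. Thus the pairings make $\mathbf{Fund}_n$ a strict pivotal category, in which planar diagrams have isotopy-invariant values.

Send $Y_k$ to the inclusion $V_k\subseteq S\otimes S$, and $Y_k^\sigma$ to its components. Then $\bar Y_k$ goes to $2\beta_k$ times the spectral projection. By Proposition 3(e), the web $B$ goes to the operator (3). Send
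$$M_k\mapsto(2\beta_k)^{-1}\bar Y_{k-1}H_k,\qquad M_k'\mapsto(2\beta_k)^{-1}\bar Y_{k-1}H_k' .\tag{12}$$
For $k=2$, these are rotations of the same triangle, as required. For $k=1$, both formulas give the chosen pairing on $V_1$, in agreement with our convention for $M_1$.

We check the relations. The operator $P_1$ carries the $[j]$-eigenspace of $B$ to the $[-j]$-eigenspace. Together with Proposition 3(d), this gives (W1) and (W2). The idempotents of §5.1 become those of Proposition 3, with $f_+=e_0$ and $f_-=e_1+e_{-1}$. So (11) gives (W4) and (W5).

For (W3), put $j=n-k$. By Proposition 3(c) and Lemma 1,
$$(e_i\otimes1)B_2(Y_k\otimes1)=0\qquad\text{for } i\ne j\pm1 .$$
Use (10) and bend the last strand down. This gives $e_iH_k(1_{\mathbf k}\otimes\bar Y_1)=0$. Since $\bar Y_1$ is surjective, $e_iH_k=0$. Therefore
$$(B-[j-1])H_k=\{j\}\,e_{j+1}H_k=\frac{\{j\}}{2\beta_{k-1}}\,Y_{k-1}\bar Y_{k-1}H_k=Y_{k-1}M_k ,$$
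by (12) and $\beta_{k-1}=\{j\}\beta_k$. The second formula in (10) gives the relation for $H_k'$ in the same way.

So $\Phi$ is a well-defined pivotal functor. It is essentially surjective by construction.

## 6. Proof of Theorem A

We work in the additive envelope of $\mathbf{Web}_n$.

**Step 1. The webs $B_i,P_i$ define a homomorphism $\psi:\mathcal A_{m,n}\to\operatorname{End}(S^{\otimes m})$ with $\Phi\psi=\phi$.**

Distant commutation and (A2) are clear, and (A3) follows from §5.1. So $B$ has spectral idempotents $e_j$ for all $|j|\le n$. By Lemma 1, it remains to prove on three strands that
$$e_{1,i}B_2e_{1,j}=0\quad\text{and}\quad e_{2,i}B_1e_{2,j}=0\qquad\text{if }|i-j|\ne1 .\tag{13}$$

Let $j=n-k\ge2$. If $k\ge1$, then (W3) and (W2) give $(B-[j+1])(B-[j-1])H_k=0$. If $k=0$, then $H_0=Y_1$ and $(B-[n-1])H_0=0$. In both cases $e_iH_k=0$ for $i\ne j\pm1$, and likewise for $H_k'$. By (10), both identities in (13) hold for $j\ge2$. Conjugating them by $P_1$ and $P_3$ respectively gives them for $j\le-2$.

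The half-turn fixes $B$ and hence each $e_j$. It exchanges $e_{1,i}B_2e_{1,j}$ with $e_{2,j}B_1e_{2,i}$. So (13) also holds when $|i|\ge2$.

In the remaining cases $|i|,|j|\le1$, so $i\equiv j\pmod2$. Then (13) holds because $B_2$ anticommutes with $P_1P_2$ and $B_1$ anticommutes with $P_2P_3$.

**Step 2. Put $N_{2r}=\psi(\mathcal A_{2r,n})\,\cup^{\otimes r}$ and $N_{2r+1}=0$. Then $\operatorname{Hom}(\mathbf 0,S^{\otimes m})=N_m$.**

By (W3) and (W1),
$$M_k=(2\beta_{k-1})^{-1}\bar Y_{k-1}(B-[n-k-1])H_k,$$
and similarly for $M_k'$. So these vertices can be eliminated. By (W1), we can also insert a spin bigon into each closed loop labelled $\mathbf k$.

In a web with only spin boundary points, every edge labelled $\mathbf k$ now joins two $Y$-vertices. A neighbourhood of this edge is a component of $Y_k\bar Y_k=2\beta_ke_{n-k}$, which is a polynomial in $B$. Components are cut out by the idempotents $(1\pm P)/2$. Hence every morphism $\mathbf 0\to S^{\otimes m}$ is a linear combination of composites of $P,B,\cup,\cap$, tensored with identities.

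Since $N_0$ contains the empty web, it suffices to show that the family $(N_m)$ is stable under these four operations. This is clear for $P$ and $B$.

Let $\cup_i$ and $\cap_i$ act in positions $i,i+1$. The zigzag identities give
$$\cup_{i+1}=2\beta_0\,e_{i+1,n}\cup_i,\qquad\cap_{i+1}=2\beta_0\cap_ie_{i+1,n}.$$
So we only need to treat $i=1$. For the cup, $\cup_1\psi(a)\cup^{\otimes r}=\psi(a^{\uparrow\uparrow})\cup^{\otimes(r+1)}$.

For the cap, let $a\in\mathcal A_{2r,n}$. By Theorem B, there is $z\in\mathcal A_{2r-2,n}$ with $\phi(z)=(2\beta_0)^{-1}\cap_1\phi(a)\cup_1$. Then $\phi(eae)=\phi(z^{\uparrow\uparrow}e)$. By Theorem B again, $eae=z^{\uparrow\uparrow}e$. So in the web category
$$\cap_1\psi(a)\cup^{\otimes r}=\cap_1\psi(eae)\cup^{\otimes r}=2\beta_0\,\psi(z)\cup^{\otimes(r-1)}\in N_{2r-2}.$$

**Step 3. The functor $\Phi$ is bijective on $\operatorname{Hom}(\mathbf 0,S^{\otimes m})$.**

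If $m$ is odd, both sides vanish, since the module $S^{\otimes m}$ has no zero weight.

Let $m=2r$, and put $p=e_{1,n}e_{3,n}\cdots e_{2r-1,n}\in\mathcal A_{m,n}$. In both categories, $p$ acts as $(2\beta_0)^{-r}\cup^{\otimes r}\cap^{\otimes r}$ and fixes $\cup^{\otimes r}$.

Suppose $\Phi(\psi(a)\cup^{\otimes r})=0$. Then $\phi(ap)=0$, so $ap=0$ by Theorem B. Hence $\psi(a)\cup^{\otimes r}=\psi(ap)\cup^{\otimes r}=0$. With Step 2, this proves injectivity.

Let $v:\Bbbk\to S^{\otimes m}$ be a module map. By Theorem B, $(2\beta_0)^{-r}\,v\circ\cap^{\otimes r}=\phi(a)$ for some $a$. Then $v=\Phi(\psi(a)\cup^{\otimes r})$. This proves surjectivity.

**Step 4. Conclusion.**

By bending strands, $\Phi$ is bijective on every $\operatorname{Hom}(S^{\otimes a},S^{\otimes b})$. By (W1), every object of $\mathbf{Web}_n$ is a retract of a tensor power of $S$. So $\Phi$ is fully faithful, and hence an equivalence.

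Finally, all objects of $\mathbf{Fund}_n$ are tilting, and every $T(\lambda)$ is a summand of one of them. This identifies the additive Karoubi envelope with the category of tilting modules. ∎
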